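# On two-colored sets of triples and Ramsey numbers of hedgehogs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Hajnal four-colored the triples of a set of size $2^{2^{ct}}$ so that every $t$ vertices span at least two colors. In their work on hedgehogs, Conlon, Fox, and Rödl asked whether some fixed number of colors is enough to make every $t$ vertices span at least three. We show that the answer is no: for every fixed $q$, every $q$-coloring of the triples of a set of size $2^{2^{o(t)}}$ has $t$ vertices spanning at most two colors. Consequently, the Ramsey number of the 4-uniform hedgehog is $2^{2^{o(t)}}$ for any fixed number of colors.

## 1 Introduction

Given a $k$-uniform hypergraph $H$, write $r(H;q)$ for the least $N$ such that every $q$-coloring of the $k$-subsets of an $N$-set contains a monochromatic $H$. Following [3], write $r_k(t;q,s)$ for the least $N$ such that every such coloring has $t$ vertices spanning fewer than $s$ colors. Thus $r_k(t;q,2)=r(K_t^{(k)};q)$.

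For triples, Erdős and Rado [4] proved that $r_3(t;q,2)\le 2^{2^{O(t)}}$ for every fixed $q$. The stepping-up construction of Erdős and Hajnal (see [7]) gives a matching lower bound for $q\ge4$, and Erdős conjectured that two colors already suffice. Hedgehogs are a test of how far the number of colors can affect such bounds.

**Definition 1.1.** The *hedgehog* $H_t^{(k)}$ has a body of $t$ vertices. For each $(k-1)$-subset of the body it has one edge, consisting of that subset and a new vertex.

Conlon, Fox, and Rödl [1] showed that $r(H_t^{(3)};4)=2^{\Theta(t)}$, whereas $r(H_t^{(3)};2)$ is polynomial in $t$. Fox and Li [6] reduced the latter bound to $O(t^2\ln t)$. The exponential lower bound comes from a coloring of pairs in which every $t$ vertices span four colors. To get a double-exponential bound for $H_t^{(4)}$ in the same way, one would need a coloring of the triples on $2^{2^{ct}}$ vertices in which every $t$ vertices span five colors. Even three colors were out of reach, and Conlon, Fox, and Rödl [1, Problem 1] asked whether there are $q$ and $c>0$ with
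$$r_3(t;q,3)\ge 2^{2^{ct}}.$$
Mubayi and Suk [12] proved $r_3(t;q,3)\ge 2^{t^{2+cq}}$ for $q\ge 9$. Dubroff, Girão, Hurley, and Yap [3] found stepping-up lemmas that force many colors in higher uniformities, but these do not apply to triples. We give a negative answer for every $q$.

**Theorem 1.2.** *For every $q\ge2$ and $\xi>0$, if $t$ is sufficiently large, then every $q$-coloring of the triples of a set of size at least $2^{2^{\xi t}}$ has $t$ vertices spanning at most two colors. That is,*
$$r_3(t;q,3)\le 2^{2^{o(t)}}.$$

By the Erdős–Hajnal construction, "two colors" cannot be replaced by "one color" when $q\ge 4$. Let $\mathrm{tw}_1(x)=x$ and $\mathrm{tw}_{k+1}(x)=2^{\mathrm{tw}_k(x)}$.

**Corollary 1.3.** *Fix $q\ge2$. Then $r_k(t;q,3)\le \mathrm{tw}_k(o(t))$ for $k\ge3$, and $r(H_t^{(k)};q)\le \mathrm{tw}_{k-1}(o(t))$ for $k\ge4$.*

Our $o(t)$ is only slightly sublinear, and we do not exclude a lower bound of the form $2^{2^{t^c}}$ for $r_3(t;q,3)$.

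The proof uses a game that extends the vertex on-line Ramsey game of Conlon, Fox, and Sudakov [2]. Simulating it requires repeated blow-ups. Blow-ups of a fixed graph or hypergraph of positive density were found by Nikiforov [13] and Mubayi [11]. We need polynomial dependence on the size of the hypergraph, and losses that add over successive blow-ups. For this we use spreadness, decoupling, and positivity, ideas due to Kelley and Meka [10] and developed for graphs by Kelley, Lovett, and Meka [9] and by Filmus, Hatami, Hosseini, and Kelman [5]. Spreadness relative to a sparser ambient structure appears in [8]. We prove all the statements of this kind that we use.

## 2 Two-colored sets of triples

Fix $q$, let $M$ be a large even integer, and put $J=[M]$. We use the parameters
$$A=M^{11},\quad 1/\varepsilon,\quad p,\quad 1/\eta,\quad 1/\delta,\quad R,\quad L,\quad 1/\zeta .$$
Each is a power of the one before it, with a sufficiently large absolute integer exponent. In particular, they are all even integers of size $M^{O(1)}$. Set
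$$\alpha=4A,\qquad \beta=9A/\eta,\qquad N=\lceil e^{2A/\zeta}\rceil .$$
Fix a $q$-coloring of the triples of a set $V$ of size $N$. Triples with a repeated vertex get color 1.

For a measure $\mu$, we write $\mu(X)$ for the integral of $X$ and $\mu_e$ for the marginal on a set $e$ of coordinates. Relative entropy is denoted by $D(\cdot\|\cdot)$. A $[0,1]$-valued function is an average of the indicators of its upper level sets. Hence a concave upper bound proved for products of indicators extends to products of $[0,1]$-valued functions. We call this *thresholding*.

**Lemma 2.1.** *Let $u,v$ be independent random vectors, let $\tilde u,\tilde v$ be independent copies, and let $c\ge1$. Suppose that each of $\langle u,\tilde u\rangle$ and $\langle v,\tilde v\rangle$ always lies in $[0,e^R]$ and exceeds $c$ with probability at most $e^{-R^3}$. Then $\langle u,v\rangle>(1+R^{-1/2})c$ with probability at most $e^{-2R}$.*

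*Proof.* Take $k=R^2$, which is even. By Cauchy–Schwarz,
$$\mathbb E\langle u,v\rangle^k=\langle \mathbb Eu^{\otimes k},\mathbb Ev^{\otimes k}\rangle\le\big(\mathbb E\langle u,\tilde u\rangle^k\,\mathbb E\langle v,\tilde v\rangle^k\big)^{1/2}\le c^k+1.$$
Now apply Markov's inequality. ∎

We use this lemma with the following vectors. Let $\Phi(a)=(\sqrt3,a)/2$, and let $\Phi^*(a)$ be its reflection in the line through the unit vector $\Phi(1)$. Then
$$\langle\Phi(a),\Phi(b)\rangle=\langle\Phi^*(a),\Phi^*(b)\rangle=\frac{3+ab}4,\qquad K(a,b):=\langle\Phi(a),\Phi^*(b)\rangle=\frac{3+3a+3b-ab}8. \tag{1}$$
The minus sign in $K$ will turn upper bounds into lower bounds.

**Lemma 2.2.** *For a real function $X(z,w)$ on a product of two finite measure spaces, define $\|X\|^{p^2}=\int\prod_{i,j=1}^pX(z_i,w_j)$. With $p'=p/(p-1)$, we have*
$$\iint X(z,w)\rho(z)\sigma(w)\le\|X\|\,\|\rho\|_{p'}\|\sigma\|_{p'}.$$

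*Proof.* Since $p$ is even, Hölder's inequality bounds the left side by $\|\sigma\|_{p'}I^{1/p}$, where
$$I=\int_w\Big(\int_z\rho X\Big)^p=\int_{z_1,\dots,z_p}\prod_i\rho(z_i)\int_w\prod_iX(z_i,w).$$
A second application gives $I\le\|\rho\|_{p'}^p\|X\|^p$. ∎

### 2.1 Special cases

We first count configurations under two kinds of spreadness assumption. In Section 2.2 we find weights satisfying these assumptions inside an arbitrary coloring.

Let $\pi_i$, for $i\in J$, be probability measures on $V$. A *configuration* consists of

- a set of variables, each assigned a class in $J$;
- a graph $\Gamma$ whose edges join variables of different classes;
- a set $H$ of triangles of $\Gamma$.

Its *faces* are its variables, the edges of $\Gamma$, and the members of $H$. In expectations the variables are independent, and a variable of class $i$ has law $\pi_i$. Given weights $g_{ij}$ and $h_{ijk}$ indexed by classes, we write $g_\Gamma$ and $h_H$ for their products over $\Gamma$ and $H$.

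#### 2.1.1 Spread pairs

Suppose that $g_{ij}:V^2\to[0,e^\beta]$ satisfy the following, for either order of $i$ and $j$.

**(S1)** $\mathbb E[g_{ij}(x,y)a(x)b(y)]\le(1+\zeta)\,\mathbb E[a(x)b(y)]^{1-\zeta/\eta}$ for all $a,b:V\to[0,1]$.

**(S2)** $\mathbb E_x|\mathbb E_yg_{ij}(x,y)-1|\le N^{-1/3}$.

Let $\Gamma$ have at most $R$ edges. Let $X\le e^{R^4}$ be a product of nonnegative functions, none of which involves both ends of an edge of $\Gamma$. Then
$$\mathbb E[g_\Gamma X]\le(1+1/R)\,\mathbb E X+e^{-L/2}. \tag{2}$$
To see this, delete the edges one at a time. If $X'\le e^L$ is the product of everything except the current edge weight $g$, then (S1) and concavity give
$$\mathbb E[gX']\le(1+\zeta)e^{L\zeta/\eta}(\mathbb EX')^{1-\zeta/\eta}\le(1+1/L)\mathbb EX'+e^{-L}.$$

**Lemma 2.3.** *Let $\Gamma$ have at most $M$ variables, let $\Gamma_0$ be an induced subgraph, and let $X\ge0$ depend only on the variables of $\Gamma_0$. Then*
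$$\mathbb E[g_\Gamma X]\ge(1-M\delta)\,\mathbb E[g_{\Gamma_0}X]-e^{-R/2}\|X\|_\infty.$$

*Proof.* For a variable $z$ and a set $Y$ of its neighbors, put $F_Y=\mathbb E_z\prod_{y\in Y}g(z,y)$. We show that $F_Y\ge1-\delta$ except with probability $e^{-R}$. The lemma then follows by adding variables one at a time, since $g_\Gamma\le e^{\beta M^2}$.

If $|Y|=1$, then (S2) gives $1-F_Y\le R^{-1/2}$ except with probability $e^{-2R}$. If $|Y|\ge2$, split $Y$ evenly into $Y_1,Y_2$. Regard
$$u=\Phi\Big(\prod_{y\in Y_1}g(z,y)\Big),\qquad v=\Phi^*\Big(\prod_{y\in Y_2}g(z,y)\Big)$$
as functions of $z$. Applying (2) to the normalized indicator of the event $\langle u,\tilde u\rangle>1+2/R$ shows that this event has probability less than $e^{-R^3}$. The same holds for $v$. By Lemma 2.1 and (1), except with probability $e^{-2R}$,
$$1-F_Y\le3(1-F_{Y_1})+3(1-F_{Y_2})+16R^{-1/2}.$$
This recursion has depth at most $\lceil\log_2M\rceil$. So $1-F_Y\le M^{O(1)}R^{-1/2}\le\delta$, except with probability $2Me^{-2R}$. ∎

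#### 2.1.2 Spread triples

Now suppose that we also have weights $h_{ijk}:V^3\to[0,e^\alpha]$. For a face $e$ of size one, two, or three, let $\tau_e$ be the measure with density $1$, $g_e$, or $g_{\partial e}h_e$, respectively, relative to the product of the $\pi_i$. Here $\partial e$ is the set of three pairs in $e$. Assume the following for every triple $e$.

**(S3)** $\tau_e$ has mass at least $1-\varepsilon$.

**(S4)** If $X_1=a_1(x)a_2(y)a_3(z)$ and $X_2=b_1(y,z)b_2(x,z)b_3(x,y)$, with all factors in $[0,1]$, then
$$\tau_e(X_1X_2)\le(1+\eta)\big(\mathbb E[g_{\partial e}X_1X_2]+e^{-L/2}\big)^{1-\eta-\zeta}(\mathbb EX_1)^\eta.$$

**Lemma 2.4.** *Consider a configuration with at most $p^2$ variables.*

*(a) If $0\le X\le e^{R^3}$, $\mathbb EX\le1$, and the variables of $X$ span no edge of $\Gamma$, then $\mathbb E[Xg_\Gamma h_H]\le1+\varepsilon$.*

*(b) If $0\le X\le1$ depends only on a face $e$, then $\mathbb E[Xg_\Gamma h_H]\le\tau_e(X)+\varepsilon$.*

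*Proof.* Delete the triples one at a time, sparing $e$ in case (b). Let $C$ and $C'$ be the expectations before and after deleting a triple $e'$. Let $X_1$ be the product of the edge weights outside $\partial e'$, and let $X_2$ be the product of the other remaining triple weights. Include $X$ in $X_1$ in case (a), and in $X_2$ in case (b).

We have $X_1\le B_1:=e^{R^4}$ and $X_2\le B_2:=e^{\alpha p^6}$, and $\mathbb EX_1\le2$ by (2). Fix the variables outside $e'$, apply (S4) to $X_1/B_1$ and $X_2/B_2$, and average using concavity. This gives
$$C\le(1+\eta)2^\eta B_1^\zeta B_2^{\eta+\zeta}\big(C'+B_1B_2e^{-L/2}\big)^{1-\eta-\zeta}\le(1+\sqrt\eta)(C'+3\eta),$$
where the last step uses $s^{1-\theta}\le s+\theta$. There are at most $p^6$ such steps. Finish by using (2) to delete all edges, except those contained in $e$ in case (b). ∎

**Lemma 2.5.** *Every configuration with at most $M$ variables satisfies $\mathbb E[g_\Gamma h_H]\ge1-\sqrt\varepsilon$.*

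*Proof.* Fix $\Gamma$ and write $C(H)=\mathbb E[g_\Gamma h_H]$. If $|H|\le1$, then $C(H)\ge1-2\varepsilon$ by Lemma 2.3 and (S3).

Suppose $|H|\ge2$, and partition the variables uniformly at random into $Y,Y',Z,W$. Let $H_1$ consist of the triples meeting each of $Y,Z,W$, and let $H_2$ consist of those meeting each of $Y',Z,W$. For distinct $e,e'\in H$, the probability that $e\in H_1$ and $e'\in H_2$ is at least $4^{-6}$. Thus $\mathbb E|H_1||H_2|\ge2^{-13}|H|^2$, and we may fix a partition with $|H_1|,|H_2|\ge2^{-13}|H|$.

Write $y,y',z,w$ for the four tuples of variables, and sort the factors of $g_\Gamma h_H$ as follows.

- $\phi(y,z,w)=h_{H_1}$ and $\psi(y',z,w)=h_{H_2}$.
- $S(z,w)$ is the product of the other factors involving both $Z$ and $W$.
- $G(y,y')$ is the product of the factors involving neither $Z$ nor $W$.
- $a$ and $\rho$ are the products of the $g$-factors and the $h$-factors, respectively, that involve $Z$ but not $W$. Define $b$ and $\sigma$ in the same way with $Z$ and $W$ exchanged.

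For fixed $y,y'$, integrate over $z$ with density $a$ and over $w$ with density $b$. By (1),
$$3C(H\setminus(H_1\cup H_2))+3C(H\setminus H_1)+3C(H\setminus H_2)-C(H)=8\,\mathbb E_{y,y'}\Big[G\iint S\,K(\phi,\psi)\,\rho\sigma\Big]. \tag{3}$$

We claim that $\|SK(\phi,\psi)\|\le1+\varepsilon$ except with probability $e^{-2R}$ over $y,y'$. Factor $a=a_0(z)a_1(y,z)a_2(y',z)$, and likewise $b$. Define a function of $z_1,\dots,z_p,w_1,\dots,w_p$ by
$$u_y=\prod_ia_1(y,z_i)\prod_jb_1(y,w_j)\bigotimes_{i,j}\Phi(\phi(y,z_i,w_j)).$$
Define $v_{y'}$ similarly from $a_2,b_2,\Phi^*,\psi$. Take inner products with respect to the density $\prod_ia_0(z_i)\prod_jb_0(w_j)\prod_{i,j}S(z_i,w_j)$. Then
$$\|SK(\phi,\psi)\|^{p^2}=\langle u_y,v_{y'}\rangle.$$
By (1), $\langle u_y,u_{\tilde y}\rangle$ is a convex combination of conditional counts, given $y,\tilde y$, of configurations made from two copies of $Y$ and $p$ copies each of $Z$ and $W$. These configurations have at most $p^2$ variables, and the two copies of $Y$ together span no edge. By Lemma 2.4(a), $\langle u_y,u_{\tilde y}\rangle>2$ has probability less than $e^{-R^3}$. This inner product always lies in $[0,e^R]$, and the same facts hold for $v$. Lemma 2.1 proves the claim, as $4^{1/p^2}\le1+\varepsilon$.

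Put $m=\int\rho\int\sigma$. Then
$$\|\rho\|_{p'}\|\sigma\|_{p'}\le e^{\alpha M^3/p}m^{1-1/p}\le(1+\varepsilon)(m+1/p).$$
Both $\mathbb E[Gm]$ and $\mathbb EG$ are counts of configurations, so they are at most $1+\varepsilon$. The exceptional pairs $(y,y')$ contribute at most $e^{-R}$ to (3). By Lemma 2.2, the right side of (3) is therefore at most $8+O(\varepsilon)$. Hence
$$1-C(H)\le9\max_{H'}(1-C(H'))+O(\varepsilon),$$
where $H'$ ranges over the subsets of $H$ of size at most $(1-2^{-13})|H|$. After $O(\ln M)$ iterations we get $1-C(H)\le M^{O(1)}\varepsilon\le\sqrt\varepsilon$. ∎

### 2.2 Proof of Theorem 1.2

#### 2.2.1 Proof outline

The Erdős–Rado argument keeps one vertex variable and repeatedly splits a twin off it. We allow every vertex to be split. This lets us replace each vertex by many descendants, create a new pair, and then keep only descendants that form a desirable color with that pair.

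We first attach a cost to colored patterns and bound how much splitting and pruning can increase it. We then eliminate the colors one at a time. Either every new triple can be made to avoid color $j$, or a large set of new vertices has color $j$ against all the descendants of some old vertex. In the second case a two-colored set grows by a constant fraction of $t$.

#### 2.2.2 The cost of a pattern

Let $G$ be a coloring of some of the triples of $J$. A *copy* of $G$ is a tuple $x\in V^J$ in which every colored triple has its prescribed color.

A *base* is a product probability measure $\pi=\prod_i\pi_i$ on $V^J$ such that every nonzero value of every $\pi_i$ is at least $N^{-2}$. A *model* is a probability measure $\nu$ proportional to $\prod_{1\le|e|\le2}f_e(x_e)$, where each $f_e$ takes values in $\{0\}\cup[N^{-2},1]$. Put
$$\mathcal Z(\nu,\pi)=\sum_{\text{copies }x}\nu(x)^{1-\eta-\zeta}\pi(x)^\eta N^{-M\zeta},\qquad \Psi(G)=-\ln\max_{\nu,\pi}\mathcal Z(\nu,\pi).$$
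We call $\Psi(G)$ the *cost* of $G$. It is zero if no triple is colored.

By Hölder's inequality, the copies have density at least $e^{-\Psi(G)/\zeta}$ in $V^J$. Since $e^{-A/\zeta}\ge N^{-1/2}>M^2/N$, we obtain:
$$\text{if }\Psi(G)\le A,\text{ then }G\text{ has a copy with distinct coordinates.} \tag{4}$$

For a probability measure $P$ on copies, define
$$\operatorname{val}(P,\nu,\pi)=D(P\|\nu)+(\eta+\zeta)P\big(\ln(\nu/\pi)\big)+\zeta P\big(\ln(N^M\pi)\big).$$
If $P^{\nu,\pi}$ is the probability measure proportional to the summand of $\mathcal Z(\nu,\pi)$, then
$$\operatorname{val}(P,\nu,\pi)=D(P\|P^{\nu,\pi})-\ln\mathcal Z(\nu,\pi). \tag{5}$$

**Lemma 2.6.** *Suppose $\Psi=\Psi(G)\le A$. There are a base $\pi$, weights $g_{ij}\in[1/N,e^\beta]$ satisfying (S1) and (S2), and a probability measure $P$ on copies of $G$, with the following properties.*

*(a) $P_{ij}\le\tau_{ij}$, and $\|P_e-\tau_e\|_1\le N^{-1/3}$ for $|e|\le2$.*

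*(b) The model $\nu^*$ proportional to $\mu=\pi\prod_{i<j}g_{ij}$ satisfies $\operatorname{val}(P,\nu^*,\pi)\le\Psi+\sqrt\delta$.*

*Proof.* Put $\kappa=\zeta^3$. Multiply the summand of $\mathcal Z$ by $\prod_ef_e^\kappa$, and maximize the resulting sum $\mathcal Z_\kappa$ over all bases $\pi$ and all functions $f_e$ with values in $[0,1]$. Here $\nu\propto\prod f_e$, and $\mathcal Z_\kappa=0$ if this product vanishes identically. Since $\mathcal Z_\kappa\le\max\prod f_e^\kappa$, the function $\mathcal Z_\kappa$ is continuous and the maximum is attained. It is at least $e^{-\Psi}N^{-2M^2\kappa}\ge e^{-\Psi-\zeta}$. Let $P$ be proportional to the summand at a maximizer. Then
$$\operatorname{val}(P,\nu,\pi)\le-\ln\mathcal Z_\kappa\le\Psi+\zeta. \tag{6}$$

**Step 1: the pair marginals are spread.** Let $E$ be a product set in the coordinates $i,j$ with $P(E)>0$. Multiplying $f_{ij}$ by $e^{-s1_E}$ and differentiating at $s=0^+$ gives $\nu(E)\le(1+2\kappa)P(E)$. Multiplying $f_{ij}$ by $1_E$ and conditioning $\pi$ on $E$ gives $P(E)\le\nu(E)^{1-\eta-\zeta}\pi(E)^\eta$. Together these imply
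$$P(E)\le e^{\zeta^2}\pi(E)^{1-\zeta/\eta}.$$
Set $g_{ij}=P_{ij}/(\pi_i\pi_j)+1/N$ on the support of $\pi_i\times\pi_j$, and $g_{ij}=1$ elsewhere. Thresholding gives (S1). Taking $E$ to be a single pair gives $g_{ij}\le2N^{4\zeta/\eta}\le e^\beta$.

Now compare $\pi$ with the base having factors $\pi_i'=(1-1/N)P_i+N^{-2}$. Maximality and Jensen's inequality give
$$\sum_iD(P_i\|\pi_i)\le\sum_iD(P_i\|\pi_i')\le2M/N.$$
Pinsker's inequality yields (S2) and (a). The measure $\nu^*$ is a model, with factors $\pi_i$ and $g_{ij}/N$. By (2) and Lemma 2.3, the mass of $\mu$ lies between $1-2M\delta$ and $1+\delta$.

**Step 2: a mixing estimate.** Let $S,e\subseteq J$ have size at most two. For a function $\theta$ of $x_e$, let $\Pi_S\theta$ be its conditional expectation under $P$ given $x_{S\cap e}$. We take $\Pi_S\theta=\theta$ if $e\subseteq S$, and otherwise use the value zero when conditioning on a null event. For every function $X$ of $x_S$ with $|X|\le1$, we claim that
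$$|\mu(X\theta)-P(X\,\Pi_S\theta)|\le4M\delta\,P(|\theta|)+e^{-R/3}\|\theta\|_\infty. \tag{7}$$

First let $X,\theta\ge0$. Use (2) to delete from $\mu(X\theta)$ all edges other than $S$ and $e$. By (a) and $g\le e^\beta$, what remains is within $e^{-R}\|\theta\|_\infty$ of $P(X\,\Pi_S\theta)$. Hence
$$\mu(X\theta)\le P(X\,\Pi_S\theta)+\delta P(\theta)+3e^{-R}\|\theta\|_\infty.$$
Lemma 2.3 gives $\mu(\theta)\ge(1-M\delta)P(\theta)-2e^{-R/2}\|\theta\|_\infty$. Subtracting the upper bound for $1-X$ gives a matching lower bound for $\mu(X\theta)$. Splitting $X$ and $\theta$ into positive and negative parts proves (7).

**Step 3: comparing $\nu$ with $\mu$.** The normalizing constant $Z_f=\sum_x\prod f_e$ lies between $\mathcal Z_\kappa^{1/\kappa}\ge e^{-(A+1)/\kappa}$ and $N^M$. Therefore
$$\nu^+=Z_f^{-1}\prod_e\max\big(f_e,e^{-1/\kappa^2}\big)$$
dominates $\nu$ and has mass at most $1+\delta$. On the support of $\pi$, the function $\Theta=\ln(\nu^+/\mu)$ has a representation $\Theta=\sum_{|e|\le2}\theta_e(x_e)$ with $\|\theta_e\|_\infty\le M^{O(1)}$.

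For any representation of this form, put $n_1=\sum_eP(|\theta_e|)$, $n_\infty=\sum_e\|\theta_e\|_\infty$, and $\Theta_S=\sum_e\Pi_S\theta_e$. Inclusion–exclusion gives
$$\Theta=\sum_{|S'|\le2}\ \sum_{S\subseteq S'}(-1)^{|S'\setminus S|}\Theta_S.$$
Indeed, $\theta_e$ contributes nothing to the inner sum unless $S'\subseteq e$, and its contributions for $S'\subseteq e$ add up to $\theta_e$. We thus have a new representation $\Theta=\sum_Sc_S\Theta_S$ with $|c_S|\le M^2$. By (7) with $X=\operatorname{sign}\Theta_S$, its parameters satisfy
$$n_1'\le M^4\big(\mu(|\Theta|)+4M\delta n_1+e^{-R/3}n_\infty\big),\qquad n_\infty'\le M^4n_\infty.$$
Since $4M^5\delta\le1/M$, a bounded number of repetitions produces a representation with $n_1\le2M^4(\mu(|\Theta|)+1)$ and $n_\infty\le M^{O(1)}$. Now (7) with $S=\emptyset$ gives
$$P(\Theta)\le\mu(\Theta)+M^6\delta\,(\mu(|\Theta|)+1).$$

We have $\mu(\Theta)\le\mu(e^\Theta-1)\le3M\delta$. Also $\mu(\max(\Theta,0))\le\mu(e^\Theta)\le2$, so $\mu(|\Theta|)\le4-\mu(\Theta)$. It follows that $P(\Theta)\le6M^6\delta$, and hence $P(\ln(\nu/\nu^*))\le7M^6\delta$. Together with (6), this proves (b). ∎

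The next lemma distributes the cost among sets of at most three coordinates, in a way that survives blowing up.

**Lemma 2.7.** *Suppose $\Psi(G)\le A$. There are numbers $\varphi_e\ge0$, for $e\subseteq J$ with $1\le|e|\le3$, such that*
$$\sum_e\varphi_e\le\Psi(G)+2M^3$$
*and the following holds. Take a configuration $(\Gamma,H)$ with variable set $J$ and class map $\sigma:J\to J$, such that $\sigma(e)$ is colored in $G$ for each $e\in H$. Let $G'$ color exactly the triples $e\in H$, giving each the color of $\sigma(e)$. Then*
$$\Psi(G')\le1+\sum_{\text{faces }e}\varphi_{\sigma(e)}.$$

*Proof.* Apply Lemma 2.6 and put $P^*=P^{\nu^*,\pi}$. By (5),
$$\mathcal Z(\nu^*,\pi)\ge e^{-\Psi(G)-\sqrt\delta},\qquad D(P\|P^*)\le\sqrt\delta.$$
So $\bar P=\min(P,P^*)$ has mass at least $1-\delta^{1/4}$. For a triple $e$, define
$$h_e=\min\big(\bar P_e/(\pi_eg_{\partial e}),\,e^\alpha\big),$$
with $h_e=0$ where $\pi_e=0$. Then $\tau_e\le P_e$ and $\tau_e\le P_e^*$.

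We check (S3) and (S4). By (2), every function $X$ of $x_e$ with values in $[0,1]$ satisfies
$$\nu^*(X)\le(1+3M\delta)\big(\mathbb E[g_{\partial e}X]+e^{-L/2}\big). \tag{8}$$
The set $E$ on which $h_e$ was truncated therefore has $\nu^*(E)\le2e^{-\alpha}$. By Hölder's inequality, $P^*(E)\le e^{A+1}\nu^*(E)^{1/2}\le e^{2-A}$. This proves (S3).

For (S4), first let all factors of $X_1,X_2$ be indicators. Conditioning $\nu^*$ on $X_1X_2=1$ gives a model, and conditioning $\pi$ on $X_1=1$ gives a base. By the definition of $\Psi(G)$,
$$P^*(X_1X_2)\le e^{\sqrt\delta}\nu^*(X_1X_2)^{1-\eta-\zeta}\pi(X_1)^\eta.$$
Thresholding and (8) give (S4).

Define the functions
$$c_i=\zeta\ln^+(N\pi_i),\qquad c_{ij}=(\eta+\zeta)\ln^+g_{ij},\qquad c_{ijk}=\ln^+h_{ijk},$$
which take values in $[0,18A]$, and put $\varphi_e=P(c_e)$. Jensen's inequality and Lemma 2.4(a) give
$$\sum_{|e|=3}\varphi_e\le D(P\|\nu^*)+\ln\nu^*\Big(\prod_{|e|=3}(1+h_e)\Big)\le D(P\|\nu^*)+M^3.$$
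For $|e|\le2$, replacing $\ln^+$ by $\ln$ lowers $P(c_e)$ by at most 1, by Lemma 2.6(a) and the inequality $s\ln(1/s)\le1/e$. Hence
$$\sum_e\varphi_e\le\operatorname{val}(P,\nu^*,\pi)+M^3+M^2\le\Psi(G)+2M^3.$$

For the given configuration, let $\pi'=\prod_i\pi_{\sigma(i)}$, and let $\nu'$ and $P'$ be the probability measures proportional to $\pi'g_\Gamma$ and $\pi'g_\Gamma h_H$. Both normalizing constants are $1+O(\sqrt\varepsilon)$, by Lemmas 2.4 and 2.5. The measure $P'$ is supported on copies of $G'$, and Lemma 2.4(b) gives $P'(c_{\sigma(e)}(x_e))\le\varphi_{\sigma(e)}+O(A\sqrt\varepsilon)$ for each face $e$. By (5),
$$\Psi(G')\le\operatorname{val}(P',\nu',\pi')\le\sum_{\text{faces }e}\varphi_{\sigma(e)}+O(M^3A\sqrt\varepsilon).$$
The error term is less than 1. ∎

#### 2.2.3 Basic facts about splitting and pruning

A *pattern* is a finite set with a $q$-coloring of all its triples. An *extension* of a pattern $F$ is a pattern $F'$ together with a surjection onto $F$ that preserves the color of each triple on which it is injective. The preimages of a vertex are its *descendants*.

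A *weighting* $m$ of $F$ assigns to its vertices positive integers with sum $M$. Divide $J$ into parts of these sizes, and color each triple meeting three parts as in $F$. Write $\Psi(F,m)$ for the cost of the result. A vector indexed by an extension *refines* $m$ if its entries over the descendants of each vertex $i$ sum to $m_i$.

**Lemma 2.8.** *Let $F''\subseteq F'$ be extensions of $F$, with weightings $m''$ and $m'$ refining $m$. Suppose that $\Psi(F',m')\le A$ and that all entries of $m'$ are at least $M/w$. Then*
$$\Psi(F'',m'')-\Psi(F,m)\le100w^6\big(\Psi(F',m')-\Psi(F,m)+3M^3\big).$$

*Proof.* Apply Lemma 2.7 to the coloring of $J$ defined by $(F',m')$. For $e\subseteq F'$ with $1\le|e|\le3$, let $\bar\varphi_e$ be the average of $\varphi$ over the sets with one element in each part indexed by $e$. Put
$$Q(z)=\sum_e\bar\varphi_e\prod_{v\in e}z_v=Q_1(z)+Q_2(z),$$
where $Q_1$ contains the terms for which $e$ projects injectively to $F$. Then $Q(m')\le\Psi(F',m')+2M^3$.

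Extend $m''$ by zeros. Map each element of a part of $(F'',m'')$ to an independent random element of the corresponding part of $(F',m')$. Lemma 2.7, applied to the complete multipartite configuration, gives $\Psi(F'',m'')\le Q(m'')+1$.

Similarly, let $z\ge0$ be any real vector refining $m$. Map each element of part $i$ of $(F,m)$ to a random element of part $v$, where the descendant $v$ is chosen with probability $z_v/m_i$. This gives
$$f(z):=Q_1(z)+1-\Psi(F,m)\ge0.$$

The value $f(z)$ is the expectation of $f$ when each $m_i$ is placed entirely on one descendant, chosen independently with probabilities $z_v/m_i$. Put $z(s)=m'+s(m''-m')$. For $0\le s\le w^{-2}$ we have $z(s)\le(1+1/w)m'$. Since $|F|\le w$, it follows that $0\le f(z(s))\le3f(m')$ on this interval.

The polynomial $f(z(s))$ has degree at most three, so Chebyshev's extremal inequality gives $f(m'')\le96w^6f(m')$. Also $Q_2(m'')\le w^3Q_2(m')$. Therefore
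$$\Psi(F'',m'')-\Psi(F,m)\le f(m'')+Q_2(m'')\le96w^6\big(Q(m')+1-\Psi(F,m)\big),$$
which proves the lemma. ∎

**Lemma 2.9.** *Suppose $\Psi(F,m)+M^{10}\le A$ and $m_x\ge2$. There is an extension $F'$, in which $x$ has two descendants and every other vertex has one, such that $\Psi(F',m')\le\Psi(F,m)+M^{10}$ for every weighting $m'$ refining $m$.*

*Proof.* Classify the copies of $(F,m)$ by the colors of all triples of $J$. One of the resulting complete colorings has cost at most $\Psi(F,m)+M^3\ln q$. It is an extension of $F$, with all weights equal to 1. Keep two elements of the part of $x$ and one element of every other part, and apply Lemma 2.8 with $w=M$. ∎

#### 2.2.4 The splitting game

A position of the game is a pattern. In a *move*, Builder chooses a vertex $x$ and adds a twin $x'$. Each triple $x'yz$ with $y,z\ne x$ inherits the color of $xyz$, and Painter colors the triples $xx'y$. Builder may also delete vertices.

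Lemma 2.8 loses a factor each time deletions are nested, so we record how a strategy is built. A *$(0,1)$-routine* is a single move. For $d\ge1$, a *$(d,T)$-routine* starting at $F$ has a *length* $\ell\ge2$ and proceeds as follows.

1. It runs at most $\ell$ subroutines in succession, chosen adaptively. Each is a $(d-1,T/\ell^d)$-routine, and the position after each has at most $|F|+\ell$ vertices.
2. Initially every vertex is an *heir*. After each subroutine, Builder chooses one descendant of each heir to be the new heir. Every subroutine but the last must leave each non-heir with exactly one descendant.
3. At the end, Builder deletes some vertices, keeping at least one descendant of every vertex of $F$.

We call $d$ the *depth* and $T$ the *price*. A routine also counts as a routine of any larger depth and price.

**Lemma 2.10.** *Consider a $(d,T)$-routine starting at $F$, and a weighting $m$ with all entries at least $M/w$. Put $\Delta=M^{10}T^{45}w^{6d}$. Suppose that $2wT^{45}\le M$ and $\Psi(F,m)+\Delta\le A$. Then some outcome $F'$ of the routine satisfies $\Psi(F',m')\le\Psi(F,m)+\Delta$ for every weighting $m'$ refining $m$.*

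*Proof.* We use induction on $d$. The case $d=0$ is Lemma 2.9. Otherwise put $T_0=T/\ell^d$, and apply the induction hypothesis to the subroutines in turn.

Give each new non-heir weight $\lceil M/(4\ell w)\rceil$, taken from the corresponding heir. There are at most $\ell$ non-heirs, so every heir keeps weight at least $M/(2w)$. After the last subroutine, divide each weight as evenly as possible among the descendants. All weights are then at least $M/(16\ell^2w)$, and the cost has increased by at most
$$\Delta_0=\ell M^{10}T_0^{45}(4\ell w)^{6(d-1)}.$$
By Lemma 2.8, after the final deletion the increase is at most $200(16\ell^2w)^6\Delta_0\le\Delta$. ∎

We will also substitute one routine into another. Suppose each move of a $(d_1,T_1)$-routine is replaced by a $(d_2,T_2)$-routine with one of two outcomes: it has the net effect of that move, or it finds a desired set of at most $b$ vertices, where $b\ge2$. In the second case all enclosing routines stop, each keeping only that set and one descendant of each of its starting vertices. A length $\ell$ at depth $i$ then becomes at most $\ell+b\le\ell b$ at depth $i+d_2$. So the result has depth $d_1+d_2$ and price at most
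$$T_2\,T_1^{d_2+1}\,b^{(d_1+d_2)^2}. \tag{9}$$

#### 2.2.5 Builder's strategy

A routine acts *at $x$* if it splits only descendants of $x$. A *labeling at $x$* assigns to each pair $uv$ of descendants of $x$ a label determined by the colors of the triples $uvy$, where $y\neq x$ ranges over the starting position.

We say that Builder can *force* a set with given properties *at rate $\rho$* if there is a constant $d$ such that, for all large $t$, some $(d,2^{\rho t})$-routine at $x$ always produces such a set among the descendants of $x$. The constants must not depend on the starting position, on $x$, or on the particular labelings. We always delete the descendants of $x$ outside the set found. A *win* is a set of $t$ vertices spanning at most two colors.

**Lemma 2.11.** *For every $0\le j\le q$ and $\rho>0$ there is $c>0$ with the following property. Given a labeling $\Lambda$ with at most $2^{ct}$ values, Builder can force at rate $\rho$ either a win, or a set of $\lceil ct\rceil$ vertices that is monochromatic in a color greater than $j$ and on which $\Lambda$ is constant.*

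*Proof.* We use induction on $j$. For $j=0$, split $\ell=\lfloor2^{\rho t}\rfloor$ twins $v_1,\dots,v_\ell$ off $x$. This is a $(1,\ell)$-routine. For $i<i'<i''$, the label of $v_iv_{i'}$ depends only on $i$, and the color of $v_iv_{i'}v_{i''}$ depends only on $i,i'$. If $c$ is small, the pigeonhole principle and the bound $r(K_s;q)\le q^{qs}$ give the required set.

Now let $j\ge1$. Let $c_0$ be the constant given by the induction hypothesis at rate $\rho/2$, and put $s=\lceil c_0t\rceil$. A *tower of height $n$* is a union of disjoint blocks $B_1,\dots,B_n$ of size $s$ such that, for each $l$, the triples of $B_1\cup\dots\cup B_l$ satisfy:

- those with at least two vertices in $B_l$ have color $j$;
- those with exactly one vertex in $B_l$ all have the same color $\gamma_l$.

A tower of height $q\lceil1/c_0\rceil+1$ contains a win, since $\lceil1/c_0\rceil$ of its blocks have the same $\gamma_l$. It therefore suffices to prove the following claim.

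**Claim.** *Let $n,k,k'\ge1$, $0\le i\le k$, and $\rho'>\rho/2$. There is $c>0$ such that the following holds. Let $\lambda$, $\lambda'$, $\Lambda$ be labelings, where $\lambda$ has values in $[k]$, $\lambda'$ has at most $k'$ values, and $\Lambda$ has at most $2^{ct}$ values. Then Builder can force at rate $\rho'$ one of the following, where $\Lambda$ is constant on each block in (ii) and (iii):*

*(i) a set as in the conclusion of the lemma;*

*(ii) a tower of height $n+1$ on which $\lambda$ is constant;*

*(iii) a tower of height $n$ on which $\lambda$ and $\lambda'$ are constant, with $\lambda>i$.*

We prove the claim by induction on $n$, and for fixed $n$ by induction on $i$. For $n=1$ and $i=0$, apply the lemma for $j-1$ to the labeling $(\lambda,\lambda',\Lambda)$. When $i=k$, outcome (iii) is impossible. Applying that case with $(\lambda,\lambda')$ in place of $\lambda$ gives the claim for $n+1$ and $i=0$. It remains to pass from $i-1$ to $i$.

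Choose $\rho_1\in(\rho/2,\rho')$. Apply the claim for $i-1$ at rate $\rho_1$, with $qk'$ in place of $k'$. This gives a constant $c_1$ and routines of some depth $d$, which we refer to as *calls*. Choose $\rho_2>0$ with
$$\rho_2<c_1/3,\qquad \rho_1+(2d+4)\rho_2<\rho'. \tag{10}$$
The lemma for $j-1$ at rate $\rho_2$ gives a constant $c_2$. Put $c=\min(c_1/3,c_2)$, and let $\mathcal R$ be the corresponding routine for $\Lambda$.

We run $\mathcal R$ at $x$, replacing its moves by the procedure below. Between moves, the set $U$ of descendants of $x$ has size at most $2\cdot2^{\rho_2t}$. We maintain the following property:
$$\text{no triple of }U\text{ has color }j,\text{ and every pair of }U\text{ has }\lambda=i. \tag{11}$$

Suppose $\mathcal R$ asks to split $z\in U$. For each $y\in U\setminus\{z\}$ in turn, make a call at $y$, enlarging $\lambda'$ so that it also records the color that a pair forms with $z$. If a call produces (i), (ii), or a tower with $\lambda>i$, then we have an outcome required by the claim, and we stop. Otherwise each $y$ has been replaced by a tower $\mathcal T_y$ of height $n$ with $\lambda=i$.

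For a pair $uv$ of descendants of $z$, let $b(uv)$ be the first $y$ such that $uva$ has color $j$ for every $a\in\mathcal T_y$. Put $b(uv)=*$ if there is no such $y$. Make a call at $z$ with $(\Lambda,b)$ in place of $\Lambda$. By (10), this labeling has at most $2^{c_1t}$ values. Again we stop unless the call produces a tower of height $n$ with $\lambda=i$. Let $B$ be one of its blocks. Then $b$ is constant on $B$.

**Case 1: $b=y$ on $B$.** Every triple of $\mathcal T_y\cup B$ with at least two vertices in $B$ has color $j$. Those with exactly one vertex in $B$ inherit the common color that the pairs of $\mathcal T_y$ formed with $z$. So $\mathcal T_y\cup B$ is a tower of height $n+1$. The pairs between $\mathcal T_y$ and $B$ inherit the label $\lambda(yz)$, which equals $i$ by (11). This is outcome (ii), and we stop.

**Case 2: $b=*$ on $B$.** Choose distinct $u,v\in B$. For each $y$, choose $a_y\in\mathcal T_y$ such that $uva_y$ does not have color $j$. Delete all descendants of $x$ except $u$, $v$, and the vertices $a_y$. Identifying $a_y$ with $y$, the net effect is a single move at $z$, and (11) still holds. We continue with $\mathcal R$.

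If we never stop early, then $\mathcal R$ finds inside $U$ either a win, or a monochromatic set of size $\lceil c_2t\rceil$, in a color greater than $j-1$, on which $\Lambda$ is constant. By (11), this color is not $j$. We then have outcome (i).

Finally we bound the price. The procedure replacing a move makes $|U|$ calls, each at a different vertex of its starting position, and each call leaves a set of size linear in $t$. Up to factors polynomial in $t$, it is therefore a routine of length $2^{\rho_2t}$, depth $d+1$, and price $2^{(\rho_1+(d+1)\rho_2)t}$. By (9), the whole strategy has constant depth and price at most $2^{(\rho_1+(2d+3)\rho_2+o(1))t}$. By (10), this is at most $2^{\rho't}$. This proves the claim and the lemma. ∎

#### 2.2.6 Completing the proof

Fix $\rho>0$. No color is greater than $q$, so Lemma 2.11 with $j=q$ gives a routine of price $T=2^{\rho t}$ that starts from a single vertex and always produces a win. Let $M$ be the least even integer that is at least $2T^{45}$. The single vertex, with weight $M$, has cost zero.

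By Lemma 2.10 with $w=1$, some winning pattern has a weighting of cost at most $M^{10}T^{45}\le A$. By (4), this pattern occurs in $V$ on distinct vertices. Hence
$$r_3(t;q,3)\le N=\exp\big(M^{O(1)}\big)\le2^{2^{O(\rho t)}},$$
where the implied constant is absolute. Since $\rho$ was arbitrary, Theorem 1.2 follows. ∎

### 2.3 Proof of Corollary 1.3

By the Erdős–Rado argument [4], every $q$-coloring of the $k$-subsets of a set of size $q^{m^{k-1}}$ has a sequence of $m$ vertices on which the color of a $k$-set depends only on its first $k-1$ elements. Therefore
$$r_k(t;q,3)\le q^{(r_{k-1}(t;q,3)+1)^{k-1}},$$
and the first assertion follows from Theorem 1.2 by induction on $k$.

For hedgehogs we use the method of popular colors from [1]. Let $t\ge k\ge4$, $v=t+\binom t{k-1}$, and $m=r_{k-1}(t;2^q,3)$. Consider a $q$-coloring of the $k$-subsets of a set of size $n=qvm^k+k$. The *list* of a $(k-1)$-set consists of the colors appearing on at least $v$ edges that contain it. Call an edge *bad* if its color is missing from the list of one of its $(k-1)$-subsets.

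There are at most $qv\binom n{k-1}$ bad edges. A random $m$-set contains at most $\binom mk qvk/(n-k+1)<1$ of them on average, so some $m$-set contains none. By the choice of $m$, this set has a subset $S$ of size $t$ whose $(k-1)$-subsets have at most two different lists.

If two lists occur, then they occur on two $(k-1)$-sets that differ in one element, and the color of their union belongs to both lists. If only one list occurs, it contains the color of any edge in $S$. In either case some color belongs to all the lists on $S$, and we can greedily complete $S$ to a hedgehog in that color. Thus
$$r(H_t^{(k)};q)\le qvm^k+k\le\mathrm{tw}_{k-1}(o(t)).$$
∎
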